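\documentclass{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Area compression in higher dimensions]{Area compression in higher dimensions: critical gauges and an asymptotic form of Gehring's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Quasiconformal mappings, mappings of finite distortion, Hausdorff dimension, multifractal spectra}

\begin{abstract}
We prove that a quasiconformal mapping in $\mathbb R^n$ with outer dilatation $K$ satisfies
$1/\dim f(A)\le K^{1/(n-1)}(1/\dim A-1/n)+1$.
Gehring's conjecture predicts this inequality with $1/n$ as the last term, so the predicted dimension is asymptotically correct as $K\to\infty$. For unbounded distortion the same argument is sharp. It gives the exact compression multifractal spectrum and the critical gauge for area compression, in every dimension, for a scale of Orlicz classes that includes $p$-integrable, subexponentially integrable and exponentially integrable distortion.
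\end{abstract}

\maketitle

\section{Introduction}

Let $f:\Omega\to\Omega'$ be a homeomorphism of finite distortion between domains of $\mathbb R^n$, $n\ge2$, and let $K_f$ be its outer distortion. Compression at a single point has been studied in all dimensions. If $K_f\le K$, then locally
\begin{equation}\label{holder}
|f(z+\lambda)-f(z)|\ge c\,|\lambda|^{K^{1/(n-1)}},
\end{equation}
see \cite{Vu}. Counterparts for $p$-integrable distortion are due to Koskela and Takkinen \cite{KT} and Clop and Herron \cite{CH1}. For exponentially and subexponentially integrable distortion see \cite{HeK,CH2}.

The multifractal spectrum asks how large a set of points can undergo a given compression. For planar quasiconformal mappings it was found in \cite{AIPS}. Hitruhin \cite{H1} treated $p$-integrable distortion in all dimensions. In that class, multiplicative constants in capacity estimates do not affect the answer. For exponentially integrable or bounded distortion they do, and this is the obstacle identified in \cite{H2}. Our aim is to remove it.

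We treat all these classes together. A \emph{profile} is a continuous non-decreasing function $k:[0,\infty)\to[1,\infty)$ such that
\begin{equation}\label{growth}
k(\ell+u)\le c_k\,e^{\beta u}k(\ell),\qquad \ell,u\ge0,
\end{equation}
for some constants $c_k$ and $0\le\beta<(n-1)^{-2}$. We say that $f$ \emph{has profile $k$} if for every compact $G\subset\Omega$ there is a constant $c_G$ with
\begin{equation}\label{profile}
\big|\{x\in G: K_f(x)^{\frac1{n-1}}>k(\ell)\}\big|\le c_G\,e^{-\ell},\qquad \ell\ge0 .
\end{equation}
The constant profile $K^{1/(n-1)}$ describes the mappings with $K_f\le K$. If $P$ is an increasing homeomorphism of $[1,\infty)$ and $P(t)/t^{p}$ is eventually non-decreasing for some $p>n-1$, then
\begin{equation}\label{orlicz}
k(\ell)=\big(P^{-1}(e^\ell)\big)^{\frac1{n-1}}
\end{equation}
is an unbounded profile. By Chebyshev's inequality, $f$ has this profile whenever $P(K_f)\in L^1_{\rm loc}$. For a profile $k$ and $0\le s<n$ put
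\[
\Lambda(L)=\frac1n\int_0^Lk(\ell)\,d\ell,\qquad
\psi_s(r)=\exp\Big(-\Lambda\Big((n-s)\log\frac1r\Big)\Big),\quad 0<r\le1 .
\]

\begin{theorem}\label{spectrum}
Let $f$ have profile $k$, where $\sup k>n$, and fix $s\in[0,n)$ and $c>0$. Let $A$ be the set of points $z\in\Omega$ that admit non-zero vectors $\lambda_j\to0$ with
\begin{equation}\label{compress}
|f(z+\lambda_j)-f(z)|\le c\,|\lambda_j|^{s}\,\psi_s(|\lambda_j|).
\end{equation}
Then $\dim A\le s$. If $k$ is unbounded, this remains true when the factor $|\lambda_j|^s$ is deleted from \eqref{compress}.
\end{theorem}

Here $\dim$ is the Hausdorff dimension. We next turn to area compression, starting with bounded distortion. Gehring \cite{G} conjectured that the radial stretching is extremal for the higher integrability of quasiconformal mappings. Through the work of Gehring and V\"ais\"al\"a \cite{GV}, the conjecture predicts that $K$-quasiconformal mappings satisfy
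\begin{equation}\label{conj}
\frac1{\dim f(A)}\le K^{\frac1{n-1}}\Big(\frac1{\dim A}-\frac1n\Big)+\frac1n .
\end{equation}
For $n=2$ this is Astala's theorem \cite{As}. Recently Huang, Bian and Li \cite{HBL}, building on \cite{A+}, found the sharp Sobolev exponent in terms of the outer dilatation in every dimension. Applied to $f^{-1}$, their theorem gives \eqref{conj} with the inner dilatation of $f$ in place of $K^{1/(n-1)}$. For a $K$-quasiconformal mapping that coefficient may be as large as $K$. Reverse H\"older arguments give the right power of $K$ but lose a dimensional factor, and \eqref{holder} gives only $1/\dim f(A)\le K^{1/(n-1)}/\dim A$. We obtain the main term of \eqref{conj} exactly.

\begin{theorem}\label{qc}
Let $K_f\le K$ almost everywhere, and let $A\subset\Omega$ have positive dimension. Then
\[
\frac1{\dim f(A)}\le K^{\frac1{n-1}}\Big(\frac1{\dim A}-\frac1n\Big)+1 .
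\]
\end{theorem}

When the distortion is unbounded, the image has to be measured with a finer gauge. For $0<s<n$ define $h_s$ by $h_s(\psi_s(r))=r^s$, that is,
\begin{equation}\label{gauge}
h_s(\rho)=\exp\Big(-\frac s{n-s}\,\Lambda^{-1}\Big(\log\frac1\rho\Big)\Big).
\end{equation}

\begin{theorem}\label{area}
Let $f$ have an unbounded profile $k$ and let $s\in(0,n)$. If $A\subset\Omega$ and $\dim A>s$, then $H^{h_s}(f(A))=\infty$.
\end{theorem}

For $P(t)=t^p$ the gauge $h_s(\rho)$ is comparable to $(\log\frac1\rho)^{-ps(n-1)/(n-s)}$, and we recover the area compression theorem of \cite{H1}. The following examples show that Theorems \ref{spectrum} and \ref{area} are sharp for every unbounded profile.

\begin{theorem}\label{example}
For every profile $k$ and every $s\in(0,n)$ there are a homeomorphism $f:\mathbb R^n\to\mathbb R^n$ with profile $k$ and a compact set $A$ with $\dim A=s$ such that
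\begin{enumerate}
\item[(a)] every $z\in A$ admits non-zero vectors $\lambda_j\to0$ with
\[|f(z+\lambda_j)-f(z)|\le2|\lambda_j|^{s/n}\psi_s(|\lambda_j|);\]
\item[(b)] $H^h(f(A))=0$ for the gauge defined by $h(r^{s/n}\psi_s(r))=r^s$, and hence also $H^{h_s}(f(A))=0$.
\end{enumerate}
If $k$ is given by \eqref{orlicz}, then $P(K_f)\in L^1_{\rm loc}$.
\end{theorem}

For exponentially integrable distortion, earlier lower bounds for the size of $f(A)$ were proved in \cite{Z,CH2,H2}. They do not match the known examples. The sharp statement is as follows.

\begin{corollary}\label{exp}
Let $p>0$ and $s\in(0,n)$, and consider the homeomorphisms with $e^{pK_f}\in L^1_{\rm loc}$. Put
\[
a(s)=\frac s{n-s}\Big(\frac{n^2}{n-1}\Big)^{\frac{n-1}n}p^{\frac1n},\qquad
\gamma(s)=\frac{n-1}{n^2}\Big(\frac{(n-s)^n}{p}\Big)^{\frac1{n-1}},
\]
and $g_a(\rho)=\exp\big(-a(\log\frac1\rho)^{(n-1)/n}\big)$.
\begin{enumerate}
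\item[(a)] If $0<a<a(s)$, then $H^s(A)>0$ implies $H^{g_a}(f(A))>0$. This fails for every $a>a(s)$.
\item[(b)] Consider the set of points $z$ that admit non-zero $\lambda_j\to0$ with
\[
|f(z+\lambda_j)-f(z)|\le\exp\Big(-\gamma(s)\Big(\log\frac1{|\lambda_j|}\Big)^{\frac n{n-1}}\Big).
\]
The supremum of its dimension over the class is $s$.
\end{enumerate}
\end{corollary}

For $n=2$ the constant $a(s)$ is the one in the examples of Clop and Herron, see \cite{CH2} and the introduction of \cite{H2}.

For bounded distortion, let $t$ be the value of $\dim f(A)$ that gives equality in \eqref{conj} when $\dim A=s\in(0,n)$. Theorems \ref{qc} and \ref{example} show that
\[
\frac t{1+t}\le\inf\{\dim f(A): K_f\le K,\ \dim A=s\}\le t .
\]
The infimum is therefore asymptotic to $\frac{ns}{n-s}K^{-1/(n-1)}$ as $K\to\infty$. To our knowledge this was not known for any $n\ge3$. We do not prove \eqref{conj} for fixed $K$, and we make no claim about the Sobolev exponent.

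\section{Prerequisites}

A homeomorphism $f:\Omega\to\Omega'$ has finite distortion if $f\in W^{1,1}_{\rm loc}$, $J_f\in L^1_{\rm loc}$ and $|Df|^n\le K J_f$ almost everywhere for some measurable $K:\Omega\to[1,\infty)$. Here $|Df|$ is the operator norm, and $K_f$ denotes the least such $K$. We write $\kappa=K_f^{1/(n-1)}$ and $\omega_n=|B(0,1)|$. The Hausdorff measure $H^h$ with gauge $h$ is defined through the sums $\sum h(\diam E_i)$.

We use three standard facts. The first is the change of variables inequality for Sobolev homeomorphisms, see the appendix of \cite{HK}: for Borel functions $\phi\ge0$,
\begin{equation}\label{cov}
\int_\Omega\phi(f(x))J_f(x)\,dx\le\int_{\Omega'}\phi(y)\,dy .
\end{equation}
The second is the isoperimetric inequality in its Sobolev form: for compactly supported $u\in W^{1,1}(\mathbb R^n)$,
\begin{equation}\label{sob}
n\,\omega_n^{1/n}\,\|u\|_{n/(n-1)}\le\|\nabla u\|_1 .
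\end{equation}
The third is the Sobolev embedding on spheres: if $q>n-1$ and $u\in W^{1,q}(B(z,r))$ is continuous, then for almost every $t\in(0,r)$,
\begin{equation}\label{morrey}
\Big(\operatorname*{osc}_{\partial B(z,t)}u\Big)^q\le c_{n,q}\,t^{q-n+1}\int_{\partial B(z,t)}|\nabla u|^q\,dH^{n-1}.
\end{equation}

All our test functions have the following form. Let $Z\subset\Omega'$ consist of $N$ points, and let $\rho,T>0$ satisfy $\overline B(w,e^T\rho)\subset\Omega'$ for all $w\in Z$. Put
\begin{equation}\label{test}
d(x)=\dist(f(x),Z),\qquad u=\min\Big\{1,\ \frac1T\log^+\frac{e^T\rho}{d}\Big\}.
\end{equation}
Then $u$ is a continuous $W^{1,1}$ function with compact support in $\Omega$. It equals $1$ on $\{d\le\rho\}$ and $0$ on $\{d\ge e^T\rho\}$. Its gradient vanishes almost everywhere on these two sets, and elsewhere $|\nabla u|\le|Df|/(Td)$. Hence \eqref{cov} gives
\begin{equation}\label{energy}
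\int_\Omega\frac{|\nabla u|^n}{K_f}\,dx\le\frac1{T^n}\sum_{w\in Z}\int_{\rho<|y-w|<e^T\rho}\frac{dy}{|y-w|^n}=n\,\omega_n\,N\,T^{1-n}.
\end{equation}

Finally we fix a local setting. Let $f$ have profile $k$ and let $Q\subset\Omega$ be compact. Choose $R\in(0,1]$ so that the closed $2R$-neighbourhood of $f(Q)$ lies in $\Omega'$, and let $G$ be the preimage of this neighbourhood. Put $v_*=\max\{c_G,|G|\}$. Choose $b>n-1$ with $b(n-1)\beta<1$, and put $q=nb/(b+1)$, so that $n-1<q<n$. The constants $C,C_1,C_2,\dots$ below depend only on these data.

By \eqref{profile}, the decreasing rearrangement of $\kappa|_G$ is at most $k(\log(v_*/w))$ at every $w\in(0,v_*]$. Let $S\subset G$ with $|S|\le v\le v_*$, and put $L=\log(v_*/v)$. For $\gamma=1$ and for $\gamma=b(n-1)$ we get from \eqref{growth} that
\begin{equation}\label{mean}
\int_S\kappa^\gamma\le\int_0^vk\Big(\log\frac{v_*}w\Big)^\gamma dw
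=v\int_0^\infty k(L+\tau)^\gamma e^{-\tau}\,d\tau\le C_1\,v\,k(L)^\gamma .
\end{equation}

\section{Multifractal spectra}

In \cite{H1} each compressed point is surrounded by one condenser, and the condensers are disjoint. We instead let balls grow continuously in the image and merge when they collide, and we follow the volume of their preimage. Between collisions the isoperimetric inequality gives the exact growth rate of this volume. The collisions cost only an additive error, which does not depend on the distortion.

Growing and merging balls were used by Jerrard \cite{J} and Sandier \cite{S} for Ginzburg--Landau vortices. Henao and Serfaty \cite{HS} combined them with the isoperimetric inequality in the study of cavitation. Our first lemma is a form of the classical isoperimetric estimate for rings; for the role of $K_f^{1/(n-1)}$ compare \cite{KM}.

\begin{lemma}\label{ring}
Let $T>0$, and let $B=\overline B(w,\rho)$ and $B'=\overline B(w,e^T\rho)$ lie in $\Omega'$. Then
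\[
\int_{f^{-1}(B'\setminus B)}\kappa\ \ge\ n\,T\,|f^{-1}(B)| .
\]
\end{lemma}

\begin{proof}
Take $u$ from \eqref{test} with $Z=\{w\}$. By \eqref{sob}, H\"older's inequality and \eqref{energy},
\[
n\,\omega_n^{\frac1n}|f^{-1}(B)|^{\frac{n-1}n}\le\int|\nabla u|
\le\big(n\,\omega_nT^{1-n}\big)^{\frac1n}\Big(\int_{f^{-1}(B'\setminus B)}\kappa\Big)^{\frac{n-1}n}.
\]
Raising this to the power $n/(n-1)$ gives the claim.
\end{proof}

The next lemma applies to any number of balls in any position. The essential point is that the coefficient of $\Lambda(L)$ is one.

\begin{lemma}\label{volume}
Let $U$ be a finite union of closed balls with centres in $f(Q)$, and suppose that the sum of their radii is $\delta\le R$. If $|f^{-1}(U)|\ge v>0$ and $L=\log(v_*/v)$, then
\[
\log\frac R\delta\le\Lambda(L)+C_1k(L).
\]
\end{lemma}

\begin{proof}
If $\overline B(w_1,r_1)$ and $\overline B(w_2,r_2)$ meet, then both lie in the closed ball with radius $r_1+r_2$ and centre $(r_1w_1+r_2w_2)/(r_1+r_2)$. Replace intersecting pairs in this way until the balls are disjoint. Then let time $t$ run from $0$, keeping the centres fixed and letting all radii grow in proportion to $e^t$. When two balls touch, merge until the family is disjoint again, and continue. Each merger reduces the number of balls, so there are finitely many merging times.

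Let $U_t$ be the union of the balls at time $t$. These sets increase with $t$ and contain $U$. The sum of the radii at time $t$ is $e^t\delta$, and every ball meets $f(Q)$. Therefore $f^{-1}(U_t)\subset G$ for $0\le t\le T:=\log(R/\delta)$. For such $t$ define
\[
V(t)=|f^{-1}(U_t)|,\qquad M(t)=\int_{f^{-1}(U_t)}\kappa,\qquad I(t)=n\int_0^tV(\tau)\,d\tau .
\]
If $[t,t']$ contains no merging time, we sum Lemma \ref{ring} over the disjoint balls and obtain $M(t')-M(t)\ge n(t'-t)V(t)$. Both $M$ and $V$ are non-decreasing, so passing to the limit in Riemann sums gives $I(t)\le M(t)$. By \eqref{mean},
\begin{equation}\label{ode}
I(t)\le\Phi(V(t)),\qquad\text{where}\quad\Phi(x)=\int_0^xk\Big(\log\frac{v_*}w\Big)dw,\quad 0\le x\le v_* .
\end{equation}

Put $t_0=\Phi(v)/(nv)$. Then $t_0\le C_1k(L)$ by \eqref{mean}, so we may assume $T>t_0$. Since $V\ge v$, we have $I(t_0)\ge\Phi(v)$. The function $W=\Phi^{-1}\circ I$ is Lipschitz on $[t_0,T]$, because $\Phi'\ge1$, and \eqref{ode} gives $v\le W\le V\le v_*$ there. For almost every $t\in[t_0,T]$,
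\[
\frac d{dt}\,\Lambda\Big(\log\frac{v_*}{W}\Big)=-\frac{\Phi'(W)W'}{nW}=-\frac{I'}{nW}=-\frac VW\le-1 .
\]
The differentiated function is Lipschitz and non-negative, and its value at $t_0$ is at most $\Lambda(L)$. Hence $T-t_0\le\Lambda(L)$.
\end{proof}

The preimage of a small ball may be long and thin, so compression of a pair of points does not directly bound a volume from below. We pass from distances to volumes with a $q$-capacity estimate of the kind used in \cite{KT,CH1,H1}. Its non-sharp constant enters only an error term.

\begin{lemma}\label{count}
Let $B_i=B(z_i,r)\subset Q$, $i=1,\dots,N$, be disjoint open balls. Suppose that for every $i$ there is a point $z_i'\in\Omega\setminus B_i$ with $|f(z_i')-f(z_i)|\le\rho$. Then
\begin{equation}\label{counting}
\log\frac1{N\rho}\le\Lambda\Big(\log\frac C{Nr^n}\Big),
\end{equation}
where $C\ge1$ does not depend on $N$, $r$, $\rho$ or the points.
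\end{lemma}

\begin{proof}
Put $F=\bigcup B_i$, $v=|F|=\omega_nNr^n$ and $L=\log(v_*/v)$. For $T>0$ with $e^T\rho\le R$, let $U^T=\bigcup_i\overline B(f(z_i),e^T\rho)$. We claim that
\begin{equation}\label{fat}
|f^{-1}(U^T)|<v/4\quad\text{implies}\quad T\le C_2k(L).
\end{equation}

Assume the first inequality, and take $u$ from \eqref{test} with $Z=\{f(z_1),\dots,f(z_N)\}$. For at least $N/2$ indices $i$, the function $u$ vanishes on at least half of $B_i$. Fix such an index. The radii $t\in(0,r)$ for which $u$ has a zero on $\partial B(z_i,t)$ form a set of measure at least $r/(2n)$. On the other hand, $u=1$ on $f^{-1}(\overline B(f(z_i),\rho))$. This set is connected and contains $z_i$ and $z_i'$, so it meets $\partial B(z_i,t)$ for every $t\in(0,r)$. Integrating \eqref{morrey} over the radii above gives $r^{n-q}\le C_3\int_{B_i}|\nabla u|^q$.

We sum over these indices and use H\"older's inequality, \eqref{energy}, and \eqref{mean} with $\gamma=b(n-1)$:
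\[
\Big(\frac{Nr^{n-q}}{2C_3}\Big)^{b+1}
\le\Big(\int_\Omega\frac{|\nabla u|^n}{K_f}\Big)^{b}\int_FK_f^{\,b}
\le C_4\,(NT^{1-n})^b\,Nr^n\,k(L)^{b(n-1)} .
\]
The same application of H\"older's inequality shows that $u\in W^{1,q}(B_i)$, as required in \eqref{morrey}. Since $(n-q)(b+1)=n$, the powers of $N$ and $r$ cancel, and \eqref{fat} follows.

Now take $T=2C_2k(L)$, $\delta=Ne^T\rho$ and $L'=L+\log4$. If $\delta\le R$, then $|f^{-1}(U^T)|\ge v/4$ by \eqref{fat}, and Lemma \ref{volume} gives
\[
\log\frac R\delta\le\Lambda(L')+C_1k(L').
\]
If $\delta>R$, this inequality is trivial. Since $k\ge1$ is non-decreasing, we conclude that
\[
\log\frac1{N\rho}=\log\frac R\delta+T+\log\frac1R\le\Lambda(L')+C_5k(L')\le\Lambda(L'+nC_5).
\]
This is \eqref{counting}.
\end{proof}

\subsection{Proof of Theorem \ref{spectrum}}

Put $\phi(r)=r^\theta\psi_s(r)$, with $\theta=s$ for the first assertion and $\theta=0$ for the second. This function is increasing. By countable stability of the dimension, it suffices to consider $A\cap Q_0$, where $Q_0$ is a compact set in the interior of a compact set $Q\subset\Omega$.

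For large integers $j$, let $A_j$ consist of the points $z\in Q_0$ for which some $\lambda$ satisfies
\[
e^{-j}\le|\lambda|<e^{1-j}\qquad\text{and}\qquad|f(z+\lambda)-f(z)|\le c\,\phi(|\lambda|).
\]
Every point of $A\cap Q_0$ belongs to infinitely many $A_j$. Choose a maximal disjoint family of balls of radius $e^{-j}$ centred in $A_j$, and let $N_j$ be their number.

Fix $\sigma\in(s,n)$ and suppose that $N_j\ge e^{\sigma j}$ for infinitely many $j$. For these $j$ we apply Lemma \ref{count} to $N=\lceil e^{\sigma j}\rceil$ of the balls, with $r=e^{-j}$ and $\rho=c\,\phi(e^{1-j})$. This gives
\[
\Lambda\big((n-s)(j-1)\big)-\Lambda\big((n-\sigma)j+\log C\big)\le(\sigma-\theta)j+O(1).
\]
For large $j$ the left side is at least $\frac1n\big((\sigma-s)j-O(1)\big)\,k\big((n-\sigma)j\big)$. Dividing by $j$ and letting $j\to\infty$, we obtain
\[
\frac{\sigma-s}n\,\sup k\le\sigma-\theta .
\]
For $\theta=s$ this contradicts $\sup k>n$. For $\theta=0$ it contradicts the unboundedness of $k$.

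Thus $N_j<e^{\sigma j}$ for all large $j$. By maximality, $A_j$ is covered by $N_j$ balls of radius $2e^{-j}$. Since $\sum_jN_je^{-\sigma'j}<\infty$ for every $\sigma'>\sigma$, we get $\dim(A\cap Q_0)\le\sigma$. Letting $\sigma\to s$ completes the proof. \qed

\section{Area compression}

As in \cite{H1}, we deduce area compression from the spectrum. After discarding the points of strong compression, we are left with a modulus of continuity for the inverse.

\begin{lemma}\label{discard}
Let $\phi$ be an increasing homeomorphism of $(0,1]$, let $s\in(0,n)$, and define $h$ by $h(\phi(r))=r^s$. Let $E$ be the set of points $z$ that admit non-zero $\lambda_j\to0$ with $|f(z+\lambda_j)-f(z)|\le\phi(|\lambda_j|)$. If $\dim E\le s<\dim A$, then $H^h(f(A))=\infty$.
\end{lemma}

\begin{proof}
The set $A\setminus E$ has dimension greater than $s$. It is the union over $m\ge1$ of the sets
\[
A^m=\{z\in A:\ |f(z')-f(z)|>\phi(|z'-z|)\ \text{ whenever } z'\in\Omega,\ 0<|z'-z|<1/m\}.
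\]
Hence some $A^m$ has a subset $A'$ with $\diam A'<1/m$ and $\dim A'>s$. For every set $D$ of small diameter,
\[
\big(\diam(A'\cap f^{-1}(D))\big)^s\le\big(\phi^{-1}(\diam D)\big)^s=h(\diam D).
\]
Pulling back fine covers of $f(A')$, we get $H^h(f(A'))\ge H^s(A')=\infty$.
\end{proof}

\subsection{Proof of Theorems \ref{qc} and \ref{area}}

Theorem \ref{area} follows from the second assertion of Theorem \ref{spectrum} and Lemma \ref{discard} with $\phi=\psi_s$.

For Theorem \ref{qc} we use the constant profile $k=K^{1/(n-1)}$, for which $\psi_s(r)=r^{k(n-s)/n}$. Suppose first that $k>n$, and let $0<s<\dim A$. By Theorem \ref{spectrum}, Lemma \ref{discard} applies with $\phi(r)=r^s\psi_s(r)$. The corresponding gauge is $h(\rho)=\rho^t$, where
\[
\frac1t=k\Big(\frac1s-\frac1n\Big)+1 .
\]
So $\dim f(A)\ge t$, and we let $s\to\dim A$.

If $k\le n$, we use \eqref{holder}, which is also the case $N=1$ of Lemma \ref{count}. It gives
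\[
\frac1{\dim f(A)}\le\frac k{\dim A}\le k\Big(\frac1{\dim A}-\frac1n\Big)+1 .
\]
This proves Theorem \ref{qc}. \qed

\subsection{Proof of Theorem \ref{example}}

We iterate radial mappings in nested balls, as in \cite{As,Z,CH1,CH2}. The number of balls per step tends to infinity, so that the gaps between them do not affect the dimension.

Put $\eta=1/(4\sqrt n)$, $r_0=N_0=1$, and for $j\ge1$ let
\[
R_j=\eta2^{-j}r_{j-1},\qquad r_j=(\eta2^{-j})^{n/s}r_{j-1},\qquad N_j=2^{nj}N_{j-1}.
\]
With $\ell_j=(n-s)\log(1/r_j)$ we have
\begin{equation}\label{param}
\ell_j-\ell_{j-1}=n\log\frac{R_j}{r_j}=O(j),\qquad N_jr_j^s=N_jR_j^ne^{\ell_{j-1}}=\eta^{nj}.
\end{equation}

The closed unit ball is the only core of generation $0$. In each core of generation $j-1$, divide the concentric cube of side $r_{j-1}/\sqrt n$ into $2^{nj}$ cubes of side $4R_j$. The centre $w$ of each small cube gives a core $\overline B(w,r_j)$ and an annulus $\{r_j<|x-w|<R_j\}$ of generation $j$. Both lie in the concentric ball of radius $r_{j-1}/2$ in the parent core. Let $A$ be the set of points that belong to a core of every generation.

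By \eqref{param}, $H^s(A)=0$. For the lower bound, let $\mu$ be the probability measure on $A$ that gives equal mass to the cores of each generation. A ball of radius $r\in[r_j,r_{j-1})$ meets at most one core of generation $j-1$, so its mass is at most $1/N_{j-1}$. Since $\log N_{j-1}/\log(1/r_j)\to s$, the mass distribution principle gives $\dim A=s$.

On an annulus of generation $j$ with centre $w$ define
\[
\ell(x)=\ell_{j-1}+n\log\frac{R_j}{|x-w|},\qquad
\varphi_j(x)=w+R_j\,e^{\Lambda(\ell_{j-1})-\Lambda(\ell(x))}\,\frac{x-w}{|x-w|}.
\]
Extend $\varphi_j$ continuously, as a dilation about $w$ on each core of generation $j$ and as the identity elsewhere. On the annuli, the radial derivative of $\varphi_j$ is $k(\ell(x))\ge1$ times the tangential one. Its distortion there is therefore $k(\ell(x))^{n-1}$.

Let $f_j=\varphi_1\circ\dots\circ\varphi_j$. This is a bilipschitz mapping. By induction, it maps each core of generation $j$ by a similarity onto a ball of radius
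\[
\rho_j=r_j^{s/n}\psi_s(r_j).
\]
The later mappings $\varphi_i$ preserve each of these cores and are the identity outside them. Since $r_j,\rho_j\to0$, both $f_j$ and $f_j^{-1}$ converge uniformly, and $f=\lim f_j$ is a homeomorphism.

Near every point outside the null set $A$ we have $f=f_j$ for some $j$. Thus $|Df|^n=K(x)J_f$ almost everywhere, where $K(x)=k(\ell(x))^{n-1}$ on the union $S$ of all annuli and $K(x)=1$ elsewhere. By \eqref{param},
\[
\int_Se^{\ell(x)}\,dx=\omega_n\sum_{j\ge1}\eta^{nj}(\ell_j-\ell_{j-1})<\infty .
\]
Chebyshev's inequality now gives \eqref{profile} for $K$. If $k$ comes from \eqref{orlicz}, then $P(K)=e^{\ell}$ on $S$, so $P(K)\in L^1_{\rm loc}$.

The computation \eqref{mean} shows that $K\in L^b_{\rm loc}$. Since $K_{f_j}\le K$ and $f_j$ preserves the unit ball $B$,
\[
\int_B|Df_j|^q\le|B|^{\frac b{b+1}}\Big(\int_BK^b\Big)^{\frac1{b+1}}.
\]
Outside $B$ each $f_j$ is the identity, and $q>1$, so $f\in W^{1,q}_{\rm loc}$. Also $J_f\in L^1_{\rm loc}$ by \eqref{cov}. Hence $f$ has finite distortion and profile $k$.

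Every $z\in A$ lies in a core of generation $j$, and this core contains a point $z+\lambda_j$ with $|\lambda_j|=r_j$. The image of the core has diameter $2\rho_j$, which proves (a). The part of $A$ in this core lies in the concentric ball of radius $r_j/2$, which the later mappings $\varphi_i$ preserve. So $f(A)$ is covered by $N_j$ sets of diameter $\rho_j$, and
\[
N_jh(\rho_j)=N_jr_j^s=\eta^{nj}\to0 .
\]
Since $h_s\le h$, this proves (b). \qed

\subsection{Proof of Corollary \ref{exp}}

Take $P(t)=e^{p(t-1)}$. Then $k(\ell)=(1+\ell/p)^{1/(n-1)}$, and
\[
\Lambda(L)\sim\frac{n-1}{n^2}\,p^{-\frac1{n-1}}L^{\frac n{n-1}}\qquad\text{as }L\to\infty .
\]
Hence, for every $\sigma\in(0,n)$ and as $r\to0$,
\[
\log\frac1{h_\sigma(r)}\sim a(\sigma)\Big(\log\frac1r\Big)^{\frac{n-1}n},\qquad
\log\frac1{\psi_\sigma(r)}\sim\gamma(\sigma)\Big(\log\frac1r\Big)^{\frac n{n-1}} .
\]
Both $a(\sigma)$ and $\gamma(\sigma)$ are continuous in $\sigma$. The first is strictly increasing and the second is strictly decreasing.

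If $a<a(s)$, choose $\sigma<s$ with $a<a(\sigma)$. Then $g_a\ge h_\sigma$ near $0$, and Theorem \ref{area} applies because $\dim A\ge s>\sigma$. If $a>a(s)$, choose $\sigma>s$ with $a(\sigma)<a$. Then $g_a\le h_\sigma$ near $0$, and Theorem \ref{example} with parameter $\sigma$ gives $H^s(A)=\infty$ and $H^{g_a}(f(A))=0$. This proves (a).

For (b), the second assertion of Theorem \ref{spectrum} bounds the dimension by every $\sigma\in(s,n)$. For every $\sigma\in(0,s)$, Theorem \ref{example} gives a mapping for which the dimension is at least $\sigma$. \qed

\end{document}
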